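\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lx}{\lessapprox}

\begin{document}

\begin{abstract}
We show that the primes have exponent of distribution $\frac12+\frac{23}{860}$ to smooth squarefree moduli, uniformly in the residue class. This improves the exponent $\frac12+\frac1{40}$ of Stadlmann, and it gives
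\[
\liminf_{n\to\infty}(p_{n+m}-p_n)=O(\exp(3.797m)).
\]
The gain comes from a $q$-van der Corput method in three variables, one of which is a factor of the modulus. The resulting complete sums are controlled by a stratification, whose dimensions we bound through moment identities.
\end{abstract}

\title{On the exponent of distribution of the primes to smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Put $P(z)=\prod_{p<z}p$. We say that the primes have \emph{exponent of distribution $\theta$ to smooth moduli} if for each $\varepsilon>0$ there is $\delta>0$ such that
\begin{equation}\label{main}
\sum_{\substack{q\le x^{\theta-\varepsilon}\\ q\mid P(x^\delta)\\ (q,a)=1}}\Bigg|\sum_{\substack{p\le x\\ p\equiv a\,(q)}}1-\frac1{\phi(q)}\sum_{\substack{p\le x\\ (p,q)=1}}1\Bigg|\ll_{A,\varepsilon}\frac{x}{\log(x)^A}
\end{equation}
for all $x>1$, $a\in\Z$ and $A>0$. The Bombieri--Vinogradov theorem gives $\theta=\frac12$, and the Elliott--Halberstam conjecture predicts $\theta=1$.

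The implied constant in \eqref{main} may not depend on $a$. This is essential in applications to gaps between primes. It also separates the problem from results such as \cite{BFI,MaynardI,Pascadi}, which use spectral theory and need $a$ to be fixed or of limited size. Zhang~\cite{Zhang} proved a form of \eqref{main} with $\theta=\frac12+\frac1{584}$. Polymath~\cite{PolyA} reached $\frac12+\frac7{300}=0.52333\ldots$, and Stadlmann~\cite{St} reached $\frac12+\frac1{40}=0.525$. Recent work on small gaps, such as \cite{St2,Astra}, uses related estimates for other families of moduli and for minorants of the primes. For the primes themselves, $\frac12+\frac1{40}$ is the largest exponent that we know of in the literature. Our main result is the following.

\begin{thm}\label{thm:main}
The primes have exponent of distribution $\frac12+\frac{23}{860}=0.52674\ldots$ to smooth moduli.
\end{thm}

The argument of \cite{St} ends by completing a sum in two variables and bounding the dual sum term by term. We find cancellation in that dual sum. The method is outlined in Section~\ref{ssec:sketch}.

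Theorem~\ref{thm:main} bears on $H_m=\liminf_{n\to\infty}(p_{n+m}-p_n)$. After the work of Maynard~\cite{Maynard}, Polymath~\cite{PolyB} and Baker and Irving~\cite{BI}, the bound $H_m\ll\exp(3.8075m)$ was obtained in \cite{St} with the help of Harman's sieve. Without that sieve we get a smaller constant.

\begin{cor}\label{cor:gaps}
We have $H_m\ll\exp(3.797m)$.
\end{cor}

Theorem~\ref{thm:main} is far from the conjectured $\theta=1$. It also stops short of $\frac12+\frac1{35}$, which the Type III estimate of \cite{PolyA} would allow. As in \cite{PolyA,St}, the obstruction is a product of five variables of size $x^{1/5}$.

\subsection{A sketch of the proof of Theorem 1}\label{ssec:sketch}

We ignore common factors and small powers of $x$ in this sketch. Let $\theta=\frac12+2\omega$. The critical case is a convolution whose shorter factor has length $N=x^{2/5}$. The dispersion method, the Cauchy--Schwarz inequality and Poisson summation reduce it to saving a small power of $x$ in the bound
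\[
\sum_{r\asymp N}\sum_{s\asymp K}\Bigg|\sum_{y\asymp Y}c_s(y)\sum_{k\asymp K}e\Big(\frac{bk}{s}\Big)\Kl_2(ayk;rs)\Bigg|\ll (NK)^{3/2},\qquad Y=x^{8\omega},\quad K=\frac{xY}{N^2}.
\]

\subsubsection{The $q$-van der Corput method of Polymath and Stadlmann}
Write $rs=dm$ with $d\mid r$ and $d\asymp N/Y$. Split the sum according to $yk$ mod $d$ and apply Cauchy--Schwarz. This removes $d$ from the modulus and makes it a smooth variable. Summing over the removed factor is an idea of \cite{PolyA}, and keeping $y$ inside the square is the idea of \cite{St}, seen here on the Fourier side.

One is left with sums modulo $m\asymp xY^2/N^2$ over the lattices
\[
\{(k_1,k_2,d):y_1k_1-y_2k_2=jd\}.
\]
A typical sum has $Z^2=x/(NY)$ terms, and we need it to be smaller than $N^2/Y^4$. Completion gives the bound $m$. This suffices when $N^4>xY^6$, that is, when $\omega<\frac1{80}$.

\subsubsection{Differencing the dual sum}
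The dual sum runs over $z=(z_1,z_2)$ in a square of side $X=m/Z$. Up to a linear change of variables, its summand is essentially
\[
F_m(z)=\Kl_3\Big(\frac{z_1z_2}{z_1+z_2};m\Big).
\]
We difference again, with a factor $g\asymp X^{3/4}$ of $s$. Since $y_1$ and $y_2$ are now fixed, the coefficients $c_s(y)$ have gone, and $g$ also becomes a smooth variable. We reach the sums
\begin{equation}\label{sk}
\sum_{z_1,z_2\asymp X}\ \sum_{g\asymp X^{3/4}}F_{m'}\Big(\frac{z+g\eta}{g^3}\Big)\overline{F_{m'}\Big(\frac z{g^3}\Big)},\qquad m'\asymp \frac{m}{X^{3/4}}.
\end{equation}
Differencing in all three variables and completing saves $X^{1/2}$ in \eqref{sk}. This improves the bound $m$ to $m^{3/4}Z^{1/4}$ on average. The condition becomes $N^{29}>x^7Y^{43}$, which is $\omega<\frac{23}{1720}$.

The final complete sums depend on three shifts and three frequencies, all in short ranges. Square-root cancellation for generic parameters is therefore not enough. We show that a loss of $p^{w/2}$ occurs only in codimension at least $2w$, and that at least $w$ of these conditions fall on the three longer parameters.

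The $q$-van der Corput method is due to Heath-Brown~\cite{HB} and Graham and Ringrose~\cite{GR}. Wu and Xi~\cite{WX} developed it for trace functions of one variable. Stratifications of exponential sums go back to Katz and Laumon~\cite{KL} and Fouvry and Katz~\cite{FK}. Bounding strata by moments follows Hooley~\cite{Hooley} and Xu~\cite{Xu}, and Pierce and Xu~\cite{PX} applied such bounds to short sums in several variables.

\subsection{Notation}

\subsubsection{Basics}
We take $x$ large and $\delta>0$ small. We write $A\lx B$ for $A\ll x^{O(\delta)}B$, where the constant in the exponent is absolute, and $A\approx B$ for $A\lx B\lx A$. Lengths and moduli are at most $x^{O(1)}$. Integers that only serve as residue classes may have any size. If $m\mid P(x^\delta)$ and $1\le T\le m$, then $m$ has a divisor in $(x^{-\delta}T,T]$. We use this fact and the divisor bound freely.

\subsubsection{Exponentials}
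Let $e(t)=\exp(2\pi it)$ and $e_m(t)=e(t/m)$. Fractions inside a function modulo $m$ are read in $\Z/m\Z$. For squarefree $m$ and $l,z\in\Z^2$ put
\begin{gather*}
\Kl_2(n;m)=\frac1{\sqrt m}\sum_{\substack{u\,(m)\\(u,m)=1}}e_m\Big(nu+\frac1u\Big),\qquad
\cK_m(l)=\Kl_2\Big(\frac{l_1}{(l_1-l_2)^2};m\Big)\Kl_2\Big(\frac{l_2}{(l_1-l_2)^2};m\Big),\\
F_m(z)=\frac1m\sum_{l\,(m)}\cK_m(l)e_m(z\cdot l),
\end{gather*}
with $\cK_m(l)=0$ if $(l_1-l_2,m)>1$. The sum $\Kl_2$ is real, and it is $\lx1$ by Weil's bound. For coprime $m_1,m_2$, the Chinese Remainder Theorem gives
\begin{equation}\label{crt}
\Kl_2(n;m_1m_2)=\Kl_2\Big(\frac n{m_2^2};m_1\Big)\Kl_2\Big(\frac n{m_1^2};m_2\Big),\qquad
F_{m_1m_2}(z)=F_{m_1}\Big(\frac z{m_2^3}\Big)F_{m_2}\Big(\frac z{m_1^3}\Big).
\end{equation}

\subsubsection{Sequences and weights}
We use the terminology of \cite[Definition 2.5]{PolyA}. A \emph{coefficient sequence at scale $N$} is a sequence $\beta(n)\ll\tau(n)^{O(1)}\log(x)^{O(1)}$ supported on $n\asymp N$. It is \emph{smooth} if $\beta(n)=\psi(n/N)$ with $\psi^{(j)}\ll_j\log(x)^{O_j(1)}$. Write
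\[
E(\beta;q,a)=\sum_{n\equiv a\,(q)}\beta(n)-\frac1{\phi(q)}\sum_{(n,q)=1}\beta(n).
\]
The \emph{Siegel--Walfisz property} is the bound $E(\beta1_{(\cdot,r)=1};q,a)\ll_A\tau(qr)^{O(1)}N\log(x)^{-A}$ for all $q,r,A$ and $(a,q)=1$.

A \emph{weight at scales $(X_1,\dots,X_n)$} is a smooth function $W$ on $\mathbb R^n$, supported in a box with any centre and with sides $\lx X_i$, such that
\[
\partial^\nu W\ll_\nu x^{O(\delta)(1+|\nu|)}X_1^{-\nu_1}\cdots X_n^{-\nu_n}.
\]
Its Fourier transform $\widehat W(\xi)$ is $\lx X_1\cdots X_n$, and is negligible unless $|\xi_i|\lx1/X_i$ for all $i$. We omit negligible errors. We fix a smooth $W_0\ge0$, supported on $[\frac12,3]$ and equal to $1$ on $[1,2]$.

\section{Key propositions}

Section~\ref{sec:equi} deduces the first proposition below from the second, which is proved in Section~\ref{sec:complete}.

\subsection{Equidistribution estimates}

\begin{prop}\label{prop:type}
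Let $\omega,\sigma>0$ satisfy
\[
688\omega+58\sigma<15,\qquad 208\omega+22\sigma<5,\qquad 208\omega+42\sigma<7,\qquad 68\omega<1,
\]
and let $\delta>0$ be small enough in terms of $\omega$ and $\sigma$. Let $\alpha,\beta$ be coefficient sequences at scales $M,N$, where $MN\asymp x$ and $x^{1/2-\sigma}\le N\le x^{1/2}$. If $\beta$ has the Siegel--Walfisz property, then for every $A>0$, uniformly in $a\in\Z$,
\begin{equation}\label{type}
\sum_{\substack{q\le x^{1/2+2\omega}\\ q\mid P(x^\delta),\ (q,a)=1}}|E(\alpha\star\beta;q,a)|\ll\frac x{\log(x)^A}.
\end{equation}
\end{prop}

\subsubsection{Proof of Theorem 1 (assuming Proposition 1)}
By \cite[Lemma 2.7 and Theorem 2.8(v)]{PolyA}, in the form given in \cite[Section 2.1.2]{St}, the estimate \eqref{type} holds with $\Lambda1_{[x,2x]}$ in place of $\alpha\star\beta$ as soon as $\omega<\frac1{12}$, $\delta<\frac14$, and the conclusion of Proposition~\ref{prop:type} holds for some $\sigma$ with
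\[
\max\Big\{\frac1{10},\ 2\omega,\ \frac1{18}+\frac{28\omega}9+\frac{2\delta}9\Big\}<\sigma<\frac12.
\]
Fix $\omega<\frac{23}{1720}$. Since $\omega<\frac1{70}$, the maximum equals $\frac1{10}$ for small $\delta$. At $\sigma=\frac1{10}$ the hypotheses of Proposition~\ref{prop:type} read $\omega<\frac{23}{1720}$, $\omega<\frac7{520}$ (twice) and $\omega<\frac1{68}$. All of them hold, so they also hold for a slightly larger $\sigma$. Dyadic decomposition and partial summation now give \eqref{main} with $\theta=\frac12+\frac{23}{860}$. \qed

\subsubsection{Proof of Corollary 1}
The estimate for $\Lambda$ just obtained implies $H_m\ll_\epsilon\exp((1+\epsilon)m/(\frac14+\omega))$; see \cite{PolyB} and \cite[Section 2.1.3]{St}. It remains to note that $(\frac14+\frac{23}{1720})^{-1}=\frac{1720}{453}<3.797$. \qed

\subsection{Complete exponential sums}

For $\Psi:\F_p^3\to\mathbb C$ and $\zeta,\xi\in\F_p^3$ put
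\begin{equation}\label{amb}
\cA(\zeta,\xi)=p^{-3}\sum_{u\in\F_p^3}\Psi(u+\zeta)\overline{\Psi(u)}\,e_p(\xi\cdot u).
\end{equation}
We list the coordinates of $t=(\zeta,\xi)$ in the order $(t_1,\dots,t_6)=(\xi_1,\xi_2,\zeta_3,\zeta_1,\zeta_2,\xi_3)$.

\begin{defn}[Well-stratified functions]\label{def:ws}
We call $\Psi$ well-stratified if $\F_p^6$ is a union of $O(1)$ sets $V$, each equipped with an integer $w\ge0$ and a set $I\subseteq\{1,\dots,6\}$, such that:
\begin{enumerate}[{\rm(i)}]
\item $\cA\ll p^{(w-3)/2}$ on $V$.
\item For $i\in I$, the coordinate $t_i$ takes $O(1)$ values on $V$ once $t_1,\dots,t_{i-1}$ are fixed.
\item $|I|\ge2w$ and $|I\cap\{4,5,6\}|\ge w$.
\end{enumerate}
All implied constants here are absolute.
\end{defn}

\begin{prop}\label{prop:local}
We have $F_p\ll1$ for all primes $p$. Suppose that $p$ exceeds a certain absolute constant $p_0$, and let $B\in\mathrm{GL}_2(\F_p)$ and $z_0,\eta\in\F_p^2$ with $\eta\ne0$. Then the following function is well-stratified:
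\[
\Psi(z,g)=1_{g\ne0}\,F_p\Big(\frac{B(z+z_0+g\eta)}{g^3}\Big)\overline{F_p\Big(\frac{B(z+z_0)}{g^3}\Big)}.
\]
\end{prop}

\section{Equidistribution estimates}\label{sec:equi}

\subsection{A summary of earlier results}

We start from the output of the dispersion method. The next lemma is \cite[Appendix A, Lemma 26]{St}, a version of \cite[Theorem 5.8]{PolyA} that keeps the smooth weight on $h$.

\begin{lemma}[Dispersion]\label{lem:disp}
Let $\omega,\delta>0$ and $0<\varepsilon<10^{-100}\delta$. Let $\alpha,\beta$ be coefficient sequences at scales $M,N$ with $MN\asymp x$ and $x^{4\omega+2\delta}<N\le x^{1/2}$, where $\beta$ has the Siegel--Walfisz property. Consider $Q,R_0>0$ with
\[
x^{-4\varepsilon-\delta}N\ll R_0\ll x^{-2\varepsilon}N,\qquad x^{1/2-\varepsilon}\ll QR_0\ll x^{1/2+2\omega+\varepsilon},
\]
a divisor $q_0\ll Q$ of $P(x^\delta)$, integers $a_0,b_1,b_2$ coprime to $q_0$, an integer $0\ne\ell\ll N/R_0$, and a smooth coefficient sequence $\psi_M$ at scale $M$. Put
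\begin{gather*}
H=\frac{x^\varepsilon R_0Q^2}{q_0M},\qquad\varphi(t)=\frac1M\sum_m\psi_M(m)e(-mt),\\
\Phi(h,n;q_1)=e_r\Big(\frac{a_0h}{nq_0q_1q_2}\Big)e_{q_0q_1}\Big(\frac{b_1h}{nrq_2}\Big)e_{q_2}\Big(\frac{b_2h}{(n+\ell r)rq_0q_1}\Big),\\
\Sigma_1=\sum_{r\asymp R_0}\ \sum_{q_1,q_2\asymp Q/q_0}\Bigg|\sum_{0<|h|\le H}\varphi\Big(\frac h{rq_0q_1q_2}\Big)\sum_n\beta(n)\overline{\beta(n+\ell r)}\,\Phi(h,n;q_1)\Bigg|.
\end{gather*}
Here $rq_0q_1q_2$ divides $P(x^\delta)$ and is coprime to $a_0b_1b_2$. The variable $n$ satisfies $(n,rq_0q_1)=(n+\ell r,q_0q_2)=1$ and $b_1(n+\ell r)\equiv b_2n\ (q_0)$. If $\Sigma_1\ll x^{-\varepsilon}(q_0,\ell)q_0^{-2}R_0Q^2N$ for all such data, then \eqref{type} holds.
\end{lemma}

\subsection{Reduction to Kloosterman sums}

Let $K,Y,R,S\ge1$ and $a,b\in\Z$. Let $|c_s(y)|\le1$, and let $W$ be a weight at scale $K$ supported on $[-K,K]$. We define
\[
\Sigma_2=\sum_{\substack{r\asymp R,\ s\asymp S\\ rs\mid P(x^\delta),\ (rs,a)=1}}\Bigg|\sum_{0<|y|\le Y}c_s(y)\sum_kW(k)\,e\Big(\frac{bk}s\Big)\Kl_2(ayk;rs)\Bigg|,\qquad C=RS.
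\]

\begin{lemma}[Reduction to $\Sigma_2$]\label{lem:red}
Let $\omega,\kappa>0$, and let $\delta$ be small in terms of them. Let $\alpha,\beta$ be as in Lemma~\ref{lem:disp}, with $x^{9\omega}\le N\le x^{1/2-3\omega}$. Suppose that $\Sigma_2\lx x^{-\kappa}C^{3/2}$ whenever
\begin{equation}\label{ranges}
Y\lx x^{8\omega},\qquad Nx^{-8\omega}\lx R\lx N,\qquad C\approx MY,\qquad K\approx MY/N.
\end{equation}
Then \eqref{type} holds.
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:disp}, and may assume $H\ge1$. The given ranges imply $H\lx x^{4\omega}/q_0$, so that $q_0\le N$. They also imply $Q/q_0\gg x^{\omega-2\varepsilon}H$.

\medskip
\textbf{Step 1: Removal of $\beta$.} Write $q_1=uv$ with $x^{5\varepsilon}H<v\le x^{5\varepsilon+\delta}H$. At the cost of a logarithm we restrict to $v\asymp V$ and $u\asymp U=Q/(q_0V)$. Replace the absolute values by coefficients of modulus one, and apply Cauchy--Schwarz in $(r,u,q_2,n)$. The congruence modulo $q_0$ confines $n$ to at most $(q_0,\ell)$ classes. We use it in the first factor and drop it from the second. This gives
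\[
\Sigma_1^2\ll x^{o(1)}\frac{(q_0,\ell)R_0UQN}{q_0^2}\,\Upsilon,
\]
where, for a fixed smooth compactly supported $\psi\ge0$,
\[
\Upsilon=\sum_{r,u,v_1,v_2,q_2}\Bigg|\sum_{h_1,h_2}\varphi\Big(\frac{h_1}{rq_0uv_1q_2}\Big)\overline{\varphi\Big(\frac{h_2}{rq_0uv_2q_2}\Big)}\sum_n\psi\Big(\frac nN\Big)\Phi(h_1,n;uv_1)\overline{\Phi(h_2,n;uv_2)}\Bigg|.
\]
Here $n$ runs over all integers for which the phases are defined. Put $C_0=R_0QUV^2$, so that $C_0\approx MH^2$. It suffices to prove $\Upsilon\ll x^{-3\varepsilon}NC_0$.

The equation $h_1v_2=h_2v_1$ has at most $x^{o(1)}HV$ solutions. These contribute $\ll x^{-5\varepsilon+o(1)}NC_0$, and we discard them.

\medskip
\textbf{Step 2: Poisson summation.} Put
\[
v_0=(v_1,v_2),\qquad y=\frac{h_1v_2-h_2v_1}{v_0}\ne0,\qquad s=q_0u[v_1,v_2]q_2.
\]
Then $rs\mid P(x^\delta)$. Colour the primes below $x^\delta$ at random with three colours. With probability $x^{-o(1)}$, the primes dividing $r$, $s/q_2$ and $q_2$ receive the first, second and third colour respectively. Losing a factor $x^{o(1)}$, we may thus fix a colouring and keep only the tuples with this property.

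Choose $a$ congruent to $a_0$, $b_1$, $b_2$ modulo the primes of the three colours. Choose $b$ congruent to $0$ and $-\ell$ modulo the primes of the second and third colours. These integers do not depend on the tuple, and the product of the two phases equals $e_{rs}(ay/(n-br))$. By Poisson summation the sum over $n$ is
\[
\frac N{rs}\sum_k\widehat\psi\Big(\frac{kN}{rs}\Big)e\Big(\frac{bk}s\Big)\mathcal S(ay,k;rs),
\]
where $\mathcal S$ is the classical Kloosterman sum. Selberg's identity states that
\[
\mathcal S(ay,k;rs)=\sum_{f\mid(y,k,rs)}f\sqrt{rs/f}\,\Kl_2(ayk/f^2;rs/f).
\]
Write $f=f_0f_1$, $r=f_0r'$, $s=f_1s'$, $y=fy'$ and $k=fk'$. The term indexed by $f$ becomes
\[
\frac N{\sqrt{r's'}}\sum_{k'}\widehat\psi\Big(\frac{k'N}{r's'}\Big)e\Big(\frac{bf_0k'}{s'}\Big)\Kl_2(ay'k';r's').
\]

\textbf{Step 3: Separation of variables.} Fix $f_0,f_1$ and a dyadic range $v_0\asymp V_0$. Then $r'\asymp R=R_0/f_0$ and $r's'\asymp C=C_0/(V_0f)$, and $0<|y'|\le Y$ with $Y\approx H^2/(V_0f)$. In particular $f\lx x^{8\omega}$. The sum over $k'$ can be truncated smoothly at $K\approx C/N$. So \eqref{ranges} holds.

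Replace $r$ inside the two factors $\varphi$ by a real variable $\lambda_1\asymp R_0$, and $r's'$ inside $\widehat\psi$ by a real variable $\lambda_2\asymp C$. The supremum of a function of $(\lambda_1,\lambda_2)$ is bounded by the mean absolute values of its derivatives $(\lambda_1\partial_1)^i(\lambda_2\partial_2)^j$ with $i,j\le1$. These derivatives cost $x^{O(\delta)}$. We may therefore treat $\lambda_1$ and $\lambda_2$ as constants.

Each $y$ comes from $O(1+Hv_0/V)=O(V_0)$ pairs $(h_1,h_2)$. Its coefficient is thus $\lx V_0$ and independent of $r$. Each $s$ comes from $x^{o(1)}$ tuples $(u,v_1,v_2,q_2)$, and we keep the one that contributes most. The contribution of $(f_0,f_1,V_0)$ to $\Upsilon$ is therefore
\[
\lx V_0NC^{-1/2}\sup\Sigma_2\lx x^{-\kappa}NC_0/f.
\]
Summing over $f_0,f_1,V_0$ finishes the proof, since $\delta$ is small in terms of $\kappa$.
\end{proof}

\subsection{The $q$-van der Corput method}

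We carry out the three differencing steps of Section~\ref{ssec:sketch} in reverse order.

\subsubsection{Three variables}

\begin{lemma}[Sums of well-stratified functions]\label{lem:3d}
Let $1\le X^{1/2}\le G\le X$. Let $m\mid P(x^\delta)$ with $X\lx m\lx XG$, and let $f\mid m$ with $f\lx X^{1/3}$. For $p\mid m$ let $\Psi_p:\F_p^3\to\mathbb C$ be $O(1)$, and well-stratified if $p\nmid f$. Then every weight $W$ at scales $(X,X,G)$ satisfies
\[
\Sigma_3:=\sum_{n\in\Z^3}W(n)\prod_{p\mid m}\Psi_p(n)\lx f^{1/2}X^{3/2}G.
\]
\end{lemma}

\begin{proof}
Define
\[
T^2=\min\{m/f,(XG)^{2/3}\},\qquad X_1=\min\{X,T^2\},\qquad D=T^2/X_1,\qquad D'=X_1/T.
\]
Then $X/f\lx X_1$ and $DD'=T$. We may assume $T>1$, as otherwise the trivial bound suffices. For either value of $X_1$ one checks that $T^3\le X_1\min\{G,X_1\}$. Hence
\begin{equation}\label{sides}
1\le D\le D',\qquad TD'\le X,\qquad TD\le G,\qquad T^2/X\le D,\qquad T^2/G\le D'.
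\end{equation}
Factor $m=m_1m_2$ with $m_2\mid m/f$ and $x^{-\delta}T^2<m_2\le T^2$. Then $m_1\lx T$. This follows from $f^3\lx m$ if $T^2=m/f$, and from $m\lx XG$ otherwise.

Shift $n$ by $m_1\zeta$, where $\zeta$ runs over the $\asymp X_1$ integer points of $[1,D']^2\times[1,D]$. This leaves the factors with $p\mid m_1$ unchanged. By Cauchy--Schwarz and \eqref{sides},
\[
|\Sigma_3|^2\lx\frac{X^2G}{X_1}\sum_{\substack{|\zeta_1|,|\zeta_2|\le D'\\|\zeta_3|\le D}}\Bigg|\sum_nW(n+m_1\zeta)\overline{W(n)}\prod_{p\mid m_2}\Psi_p(n+m_1\zeta)\overline{\Psi_p(n)}\Bigg|.
\]
Apply Poisson summation modulo $m_2$. By \eqref{sides}, only frequencies with $\xi_1,\xi_2\lx D$ and $\xi_3\lx D'$ matter. With $\cA_p$ defined by \eqref{amb}, we obtain
\begin{equation}\label{box}
|\Sigma_3|^2\lx\frac{(X^2G)^2}{X_1}\sum_{\substack{t=(\zeta,\xi)\\ t_i\lx D_i}}\ \prod_{p\mid m_2}\Big|\cA_p\Big(m_1\zeta,\frac\xi{m_2/p}\Big)\Big|,
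\end{equation}
where $D_i=D$ for $i\le3$ and $D_i=D'$ for $i\ge4$. It remains to show that the sum over $t$ is $\lx1$.

For each $p\mid m_2$ choose one of the sets in Definition~\ref{def:ws}, with data $(w_p,I_p)$. There are $x^{o(1)}$ choices in total. On the corresponding points $t$, the product in \eqref{box} is $\lx T^{-3}\prod_pp^{w_p/2}$.

To count these points, write $\prod_{p:\,i\in I_p}p=T^{2\theta_i}$ with $0\le\theta_i\le1$. Once $t_1,\dots,t_{i-1}$ are fixed, $t_i$ lies in $x^{o(1)}$ classes modulo this product. Since $1\le D_i\le T^2$, the number of points is
\[
\lx\prod_{i=1}^6\big(1+D_iT^{-2\theta_i}\big)\ll\prod_{i=1}^6D_i^{1-\theta_i}=T^3\prod_{p\mid m_2}\Big(\prod_{i\in I_p}D_i\Big)^{-\log p/\log T^2}.
\]
Property (iii) gives $\prod_{i\in I_p}D_i\ge(DD')^{w_p}=T^{w_p}$. So the number of points is $\lx T^3\prod_pp^{-w_p/2}$, as required.
\end{proof}

\subsubsection{Two variables, on average over the modulus}

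\begin{lemma}[Improving on completion]\label{lem:2d}
Let $m_0\in\mathbb N$, $S\gg1$, $Z\ge1$ and $\cM=m_0S$. Let $L$ be an integral $2\times2$ matrix, let $\mathbf b\in\Z^2$, and let $W$ be a weight at scales $(Z,Z)$. Then
\[
\sum_{\substack{s\asymp S,\ m_0s\mid P(x^\delta)\\(m_0s,\det L)=1}}\Bigg|\sum_{n\in\Z^2}W(n)\,e\Big(\frac{\mathbf b\cdot n}s\Big)\cK_{m_0s}(Ln)\Bigg|\lx S\Big(\cM^{3/4}Z^{1/4}+Z^{3/2}+\frac{m_0Z^2}S\Big).
\]
\end{lemma}

\begin{proof}
The inner sum is trivially $\lx Z^2$. This is enough if $S\le m_0$ or $Z\le\cM^{3/7}$, so we assume that neither holds.

Write $m=m_0s$ and $X=\cM/Z$, and put $z_0=m_0\mathbf b$. Let $B$ be an integral matrix that inverts the transpose of $L$ modulo every prime $p<x^\delta$ with $p\nmid\det L$. By Fourier inversion and Poisson summation, the inner sum equals
\[
\frac1m\sum_{z\in\Z^2}\widehat W\Big(\frac zm\Big)F_m(B(z+z_0))=\frac{Z^2}m\,\Upsilon(s),\qquad
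\Upsilon(s)=\sum_{z\in\Z^2}W^*\Big(\frac zm\Big)e_m(-n_0\cdot z)F_m(B(z+z_0)).
\]
Here $n_0$ is an integer point next to the support of $W$, and $W^*$ is a weight at scales $(1/Z,1/Z)$ centred at the origin. None of $B,z_0,n_0,W^*$ depends on $s$.

By Proposition~\ref{prop:local} and \eqref{crt} we have $F_m\lx1$. So the inner sum is $\lx\cM+Z^2/\cM$, which is enough if $Z\ge\cM^{2/3}$. In the remaining range put
\[
G=\max\{X^{3/4},Z^{1/2}\}.
\]
Then $G\le\min\{X,Z\}\le\cM^{1/2}\le S$ and $X\le\cM/G\le XG$.

Factor $s=gs'$ with $g\approx G$, and restrict $g$ to a dyadic interval $[G_1,2G_1]$. Fix $s'$ and put $m'=m_0s'\approx\cM/G$. In \eqref{crt}, the factor modulo $g$ is $\lx1$ and depends on $z$ only through $z$ mod $g$. We split $z$ into classes modulo $g$ and apply Cauchy--Schwarz. By positivity we may then let $g$ run over all integers coprime to $m'$, with weight $W_0(g/G_1)$.

Expand the square, writing the two variables as $z+g\eta$ and $z$. The linear phases combine to $e_{m'}(-n_0\cdot\eta)$, which does not involve $z$ or $g$. Hence
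\[
\Big(\sum_g|\Upsilon(gs')|\Big)^2\lx G^3\sum_{|\eta|\lx X/G}\Bigg|\sum_{\substack{z,g\\(g,m')=1}}W_\eta(z,g)F_{m'}\Big(\frac{B(z+z_0+g\eta)}{g^3}\Big)\overline{F_{m'}\Big(\frac{B(z+z_0)}{g^3}\Big)}\Bigg|,
\]
where
\[
W_\eta(z,g)=W_0\Big(\frac g{G_1}\Big)W^*\Big(\frac z{gm'}+\frac\eta{m'}\Big)\overline{W^*\Big(\frac z{gm'}\Big)}
\]
is a weight at scales $(X,X,G)$.

For $\eta=0$ the inner sum is $\lx X^2G$. For $\eta\ne0$, let $f$ be the product of the primes $p\mid m'$ with $p\le p_0$ or $p\mid(\eta_1,\eta_2)$. Then $f\ll(\eta_1,\eta_2)\lx X^{1/4}$. At every other prime, \eqref{crt} and Proposition~\ref{prop:local} show that the local factor is well-stratified. Lemma~\ref{lem:3d} bounds the inner sum by $(\eta_1,\eta_2)^{1/2}X^{3/2}G$. Therefore
\[
\Big(\sum_g|\Upsilon(gs')|\Big)^2\lx G^3\big(X^2G+(X/G)^2X^{3/2}G\big)\ll G^4X^2.
\]
There are $\lx S/G$ values of $s'$. The total is thus $\lx(Z^2/\cM)SGX=SZG$, and $ZG=\max\{\cM^{3/4}Z^{1/4},Z^{3/2}\}$.
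\end{proof}

\subsubsection{Common factors}

For non-zero integers $y_1,y_2,j$ let $\Gamma=\{(k_1,k_2,d)\in\Z^3:y_1k_1-y_2k_2=jd\}$. For $m=m_0s$ we define a function on $\Gamma$ by
\[
\Omega_{m_0,s}(k_1,k_2,d)=1_{(d,m)=1}\,e\Big(\frac{b(k_1-k_2)}s\Big)\Kl_2\Big(\frac{ay_1k_1}{d^2};m\Big)\Kl_2\Big(\frac{ay_2k_2}{d^2};m\Big).
\]

\begin{lemma}[Removing a coprimality condition]\label{lem:gcd}
Identify $\Gamma$ with $\Z^2$ by any basis. Let $W$ be a weight at scales $(Z,Z)$ with $Z\ge1$, and put $\cM=M_0S$. Then
\[
\sum_{\substack{m_0\asymp M_0,\ s\asymp S\\ m_0s\mid P(x^\delta),\ (m_0s,a)=1}}\Big|\sum_{n\in\Gamma}W(n)\Omega_{m_0,s}(n)\Big|\lx\cM\Big(\cM^{3/4}Z^{1/4}+Z^{3/2}+\frac{M_0Z^2}S\Big).
\]
\end{lemma}

\begin{proof}
Fix $f_0=(m_0,y_1y_2j)$ and $f_1=(s,y_1y_2j)$, for which there are $x^{o(1)}$ choices. Put $f=f_0f_1$. This leaves $O(\cM/f)$ pairs $(m_0,s)$, so the trivial bound suffices if $f>Z$.

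Otherwise write $n=n_1+fn'$, with $n_1$ in one of $f^2$ classes. On each class the factor modulo $f$ in \eqref{crt} is constant and $\lx1$. The factor modulo $m/f$ is
\[
\cK_{m/f}\Big(\frac{f^2}{aj^2}(y_1k_1,y_2k_2)\Big).
\]
The map $n\mapsto(y_1k_1,y_2k_2)$ has determinant dividing $y_1y_2j$. Take all inverses modulo the product of the primes $p<x^\delta$ with $p\nmid ay_1y_2j$. The last display then equals $\cK_{m/f}(L(n'+n_2))$, where $L$ and $n_2$ are integral and independent of $m$, and $(\det L,m/f)=1$. The linear phase is a constant times $e(\mathbf b\cdot n'/(s/f_1))$, with $\mathbf b\in\Z^2$ independent of $m$.

After translating $n'$, apply Lemma~\ref{lem:2d} with $m_0/f_0$, $S/f_1$ and $Z/f$. Each of the three terms in its bracket is smaller by a factor at least $f$ than the corresponding term here. Together with the count $O(\cM/f)$, this pays for the $f^2$ classes.
\end{proof}

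\subsubsection{Upper bounds on $\Sigma_2$}

\begin{lemma}[Bounding $\Sigma_2$]\label{lem:kl}
Suppose that $1\le\Delta\le R$, $Y\le K$ and $K^7\le\Delta^7Y$. Then
\[
\Big(\frac{\Sigma_2}C\Big)^2\lx\Delta KY+\frac{C^{3/4}K^{9/8}Y^{23/8}}{\Delta^{13/8}}+\frac{K^{7/4}Y^{9/4}}{\Delta^{1/4}}+\frac{K^2Y^{9/4}R^2}{C\Delta}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Differencing.} Factor $r=dm_0$ with $d\approx\Delta$. After a dyadic subdivision, which changes $\Delta$ by a factor $x^{O(\delta)}$, we may assume $d\in[\Delta,2\Delta]$. Put
\[
M_0=R/\Delta,\qquad\cM=C/\Delta,\qquad J=4KY/\Delta,\qquad Z=(K\Delta/Y)^{1/2}.
\]
The last hypothesis says that $J^{7/8}\lx Y$.

In \eqref{crt}, the factor modulo $d$ depends on $(y,k)$ only through $yk$ mod $d$. Split the sum according to this class, apply Cauchy--Schwarz, and smooth the sum over $d$. On expanding the square we get pairs with $y_1k_1-y_2k_2=jd$ and $|j|\le J$. The equation $y_1k_1=y_2k_2$ has $\lx KY$ solutions. Therefore
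\begin{equation}\label{first}
\Big(\frac{\Sigma_2}C\Big)^2\lx\Delta KY+\sum_{0<|y_1|,|y_2|\le Y}\ \sum_{0<|j|\le J}\Xi(y_1,y_2,j),
\end{equation}
where, with $m_0$ and $s$ as in Lemma~\ref{lem:gcd},
\[
\Xi(y_1,y_2,j)=\frac1\cM\sum_{m_0,s}\Bigg|\sum_{(k_1,k_2,d)\in\Gamma}W(k_1)\overline{W(k_2)}W_0\Big(\frac d\Delta\Big)\Omega_{m_0,s}(k_1,k_2,d)\Bigg|.
\]
We may assume $J\ge1$.

\medskip
\textbf{Step 2: A single lattice.} Let $1/Z_1\le1/Z_2$ be the successive minima of $\Gamma$ for the norm $\max\{|k_1|/K,|k_2|/K,|d|/\Delta\}$. In a reduced basis, the weight in $\Xi$ is at scales $(Z_1,Z_2)$. In the $(k_1,k_2)$-plane, the unit ball has area $\gg K|j|\Delta/Y$ and the lattice has covolume at most $|j|$. Minkowski's second theorem gives $Z_1Z_2\gg Z^2$. With $\Theta=\max\{1,Z_1/Z\}$ we thus have
\[
Z/\Theta\ll Z_2\le Z_1\le\Theta Z.
\]
A non-zero vector of $\Gamma$ has $(k_1,k_2)\ne0$. Hence $Z_1\le K$ and $\Theta\ll J^{1/2}\lx Y$.

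If $Z_2\ge1$, split the weight into $O(Z_1/Z_2)$ weights at scales $(Z_2,Z_2)$ and apply Lemma~\ref{lem:gcd}. If $Z_2<1$, use the trivial bound $\Xi\lx1+Z_1$. In both cases
\begin{equation}\label{one}
\Xi(y_1,y_2,j)\lx\Theta^{7/4}\Big(\cM^{3/4}Z^{1/4}+Z^{3/2}+\frac{Y^{1/4}M_0Z^2}S\Big).
\end{equation}

\textbf{Step 3: Counting skew lattices.} If $\Theta\ge\Theta_0>1$, then $\Gamma$ contains a vector with $0<\max|k_i|\ll J^{1/2}/\Theta_0$. When this vector has $d\ne0$, the values of $y_1,y_2,k_1,k_2$ leave $x^{o(1)}$ choices for $j$. When $d=0$, the values of $y_1,k_1$ leave $x^{o(1)}$ choices for $y_2$. So the number of triples $(y_1,y_2,j)$ with $\Theta\ge\Theta_0$ is $\lx Y^2J\Theta_0^{-2}+YJ^{3/2}\Theta_0^{-1}$. Summing dyadically up to $\Theta_0\asymp J^{1/2}$ gives
\[
\sum_{y_1,y_2,j}\Theta^{7/4}\lx Y^2J+YJ^{15/8}\lx Y^2J.
\]
Insert this and \eqref{one} into \eqref{first}, and substitute the values of $M_0,\cM,J,Z$.
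\end{proof}

\subsection{Proof of Proposition 1}

Write $N=x^\gamma$. Parts (ii) and (iv) of \cite[Theorem 2.8]{PolyA} give \eqref{type} for $\gamma\ge\frac12-\sigma_0$, provided that $56\omega+16\delta+4\sigma_0<1$ and $68\omega+14\delta<1$. Since $68\omega<1$, we may take $\sigma_0=3\omega$.

Now let $\frac12-\sigma\le\gamma\le\frac12-3\omega$. The hypotheses show that the four numbers
\[
\mu_1=29\gamma-7-344\omega,\qquad\mu_2=11\gamma-3-104\omega,\qquad\mu_3=21\gamma-7-104\omega,\qquad\mu_4=\gamma-26\omega
\]
exceed a positive constant depending only on $\omega$ and $\sigma$. For the last one, note that $11\mu_4=\mu_2+3-182\omega$. Choose $\kappa>0$ much smaller than this constant, and then $\delta$ much smaller than $\kappa$.

Assume \eqref{ranges} and take $\Delta=Nx^{-8\omega-2\kappa}$. Then $1\le\Delta\le R$ and $Y\le K$, and
\[
\frac{K^7}{\Delta^7Y}\lx x^{-\mu_3+14\kappa}.
\]
So Lemma~\ref{lem:kl} applies. Divide its bound by $C$, and substitute $C\approx xY/N$, $K\approx xY/N^2$ and $R\lx N$. Each term then increases with $Y$. Using $Y\lx x^{8\omega}$, we find
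\[
\frac{\Sigma_2^2}{C^3}\lx x^{-2\kappa}+x^{(-\mu_1+26\kappa)/8}+x^{(-\mu_2+2\kappa)/4}+x^{-\mu_4+2\kappa}\ll x^{-2\kappa}.
\]
Lemma~\ref{lem:red} now gives \eqref{type}. \qed

\section{Complete exponential sums}\label{sec:complete}

It remains to prove Proposition~\ref{prop:local}. In this section $p$ is a large prime, $\F$ runs over the finite extensions of a finite field $\F_0$ of characteristic $p$, and $q=|\F|$. We put $\psi=e_p\circ\operatorname{Tr}_{\F/\F_p}$. Replacing $p$ and $e_p$ by $q$ and $\psi$ defines $F$, $\Psi$ and $\cA$ over every $\F$.

A \emph{trace function} is the family of trace functions of a complex of $\ell$-adic sheaves that is mixed with integer weights. Our functions are built from additive characters of rational functions of bounded degree, by products, sums over variables and powers of $q^{1/2}$. They are therefore trace functions by \cite{Deligne}, and their complexity in the sense of \cite[Sections 6 and 7]{QST} is bounded independently of $p$. We need uniformity in $p$ only in Lemmas~\ref{lem:F} and~\ref{lem:strat}. All other estimates serve to determine dimensions and weights, and their implied constants need only be independent of $\F$.

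\subsection{The function $F$}

Let $\Kl_3(c)=q^{-1}\sum_{u_1u_2u_3=c}\psi(u_1+u_2+u_3)$ for $c\ne0$. Put $F^\circ(z)=\Kl_3(z_1z_2/(z_1+z_2))$ if $z_1z_2(z_1+z_2)\ne0$, and $F^\circ(z)=0$ otherwise.

\begin{lemma}[Evaluating $F$]\label{lem:F}
We have $|F(0)|\le1$, and $F(z)=F^\circ(z)+O(q^{-1/2})$ for $z\ne0$. In particular $F\ll1$.
\end{lemma}

\begin{proof}
Put $d=l_1-l_2$ and $s=z_1+z_2$. Write $\Kl_2(l_i/d^2)=q^{-1/2}\sum_{u_i\ne0}\psi(l_iu_i+1/(d^2u_i))$ and sum over $l_2$. This gives
\[
F(z)=\frac1q\sum_{\substack{d,u_1,u_2\ne0\\u_1+u_2=-s}}\psi\Big(d(u_1+z_1)-\frac s{d^2u_1u_2}\Big).
\]
For $s=0$ the value is $1/q-1_{z=0}$. For $s\ne0$ the substitution $v_i=du_i$ gives
\[
F(z)=\frac1q\sum_{v_1,v_2\ne0}\psi\Big(\frac{z_2v_1}s-\frac{z_1v_2}s-\frac s{v_1v_2}\Big)-\frac1q\sum_{v\ne0}\psi\Big(v+\frac s{v^2}\Big).
\]
The first term is $F^\circ(z)$ if $z_1z_2\ne0$, and $1/q$ otherwise. The second is $O(q^{-1/2})$ by Weil's bound. Finally $|\Kl_3|\le3$ by Deligne's bound.
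\end{proof}

\subsection{Stratifications}

The next lemma is a standard consequence of \cite{Deligne,QST}; compare \cite{Xu}.

\begin{lemma}[Strata and their weights]\label{lem:strat}
Let $\Phi$ be a trace function on $\A^n$. There is a finite partition of $\A^n$ into smooth connected locally closed $\F_0$-subvarieties $V$, each equipped with $w\in\Z\cup\{-\infty\}$ and a set $I\subseteq\{1,\dots,n\}$ of size $\codim V$, such that:
\begin{enumerate}[{\rm(a)}]
\item $\Phi\ll q^{w/2}$ on $V(\F)$.
\item $\sum_{V(\F)}|\Phi|^2\gg q^{\dim V+w}$ for infinitely many $\F$.
\item For $i\in I$, the coordinate $t_i$ takes $O(1)$ values on $V$ once $t_1,\dots,t_{i-1}$ are fixed.
\end{enumerate}
The number and degrees of the strata, and the constants in {\rm(a)} and {\rm(c)}, are bounded in terms of $n$ and the complexity.
\end{lemma}

\begin{proof}
Let $Y$ be an irreducible closed subvariety of bounded degree, starting with $Y=\A^n$. Let $I$ be the set of $i$ such that $t_i$ is algebraic over $\F_0(t_1,\dots,t_{i-1})$ in the function field of $Y$. Then $|I|=\codim Y$. Each $i\in I$ gives a relation of bounded degree whose leading coefficient in $t_i$ does not vanish identically on $Y$.

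Remove from $Y$ the zeros of these leading coefficients, the singular locus, and the locus where the restricted complex is not lisse. Call the remainder $V$. It satisfies (c). The removed set has smaller dimension, and it has bounded degree by \cite[Section 6]{QST}. We repeat the construction on its components.

On $V$ we have $\Phi=\sum_jn_j\Phi_j$, where the $n_j$ are non-zero integers and the $\Phi_j$ come from distinct irreducible lisse sheaves. These sheaves are pure, and their total rank, with multiplicities, is bounded. Let $w$ be their largest weight. Then (a) holds. By Deligne's theorem, $q^{-\dim V-w}\sum_{V(\F)}|\Phi|^2$ differs by $o(1)$ from a finite sum $\sum_hc_h\lambda_h^{[\F:\F_0]}$ with $|\lambda_h|=1$. By Schur's lemma, its mean value over the degree $[\F:\F_0]$ is $\sum n_j^2>0$, where the sum is over the sheaves of weight $w$. This proves (b).
\end{proof}

\subsection{Fourier transforms with full support}

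Let $\cG$ be a lisse sheaf on a dense open subset of $\A^{n-r}\times\A^r$. We call a geometric point $u_0\in\A^n$ a \emph{corner} of $\cG$ if near $u_0$
\[
\cG\cong\mathcal E\otimes\pi_1^*\cG_1\otimes\dots\otimes\pi_r^*\cG_r,
\]
with the following properties. The sheaf $\mathcal E$ is lisse at $u_0$. The functions $\pi_i$ vanish at $u_0$ and are \'etale coordinates on the fibre $\A^r$ through $u_0$. Each $\cG_i$ is lisse on $\mathbb G_m$ and ramified at $0$, with unipotent local monodromy there if $i<r$.

\begin{lemma}[No concentration on subvarieties]\label{lem:flat}
Suppose that $\cG$ is geometrically irreducible, pure of weight $0$, and has a corner. Extend its trace function $\Phi_\cG$ by zero, and let $\Phi$ satisfy $\sum_{\F^n}|\Phi-\Phi_\cG|^2\ll q^{n-1}$. Let $\widetilde\Phi$ be the unitary Fourier transform of $\Phi$ in the last $r$ variables. Then $\sum_{Y(\F)}|\widetilde\Phi|^2\ll q^{n-1}$ for every subvariety $Y$ of dimension less than $n$.
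\end{lemma}

\begin{proof}
Let $\cP$ be the middle extension of $\cG$ to $\A^n$, with $\cG$ placed in degree $0$. The sheaf $\mathcal H^i(\cP)$ has weights at most $i$, and for $i>0$ its support has codimension at least $i+1$. So the squared trace function of $\cP$ sums to $O(q^{n-1})$ over any subvariety of positive codimension. By Plancherel's theorem we may thus replace $\Phi$ by the trace function of $\cP$.

The fibrewise Fourier transform $\widetilde\cP$ is again pure, irreducible and perverse up to shift \cite{KL}. If its support is all of $\A^n$, then it is the middle extension of a lisse sheaf, and the same observation proves the lemma. It therefore suffices to prove full support, and we may assume $r\ge1$.

The locus $\pi_1=\dots=\pi_r=0$ is \'etale over $\A^{n-r}$ near the given corner. So a general fibre contains a corner $u_0$. Restrict $\cP$ to this fibre. Near $u_0$ it equals $\mathcal E\otimes\bigotimes_i\pi_i^*j_*\cG_i$, where $j:\mathbb G_m\to\A^1$. For $i<r$, the perverse sheaf $j_*\cG_i[1]$ is \'etale locally at $0$ a successive extension of constant sheaves and at least one skyscraper. Hence $\cP$ is locally a successive extension of shifts of the sheaves
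\[
\pi_r^*j_*\cG_r\quad\text{restricted to}\quad Y_I=\{\pi_i=0\text{ for }i\in I\},\qquad I\subseteq\{1,\dots,r-1\}.
\]
The set $I=\{1,\dots,r-1\}$ occurs, and always with the same shift.

Let $\lambda$ be a general linear form on the fibre, and consider vanishing cycles with respect to $\lambda$ near $u_0$. If $I\ne\{1,\dots,r-1\}$, then $(\lambda,\pi_r):Y_I\to\A^2$ is smooth, so there are none. If $I=\{1,\dots,r-1\}$, then $Y_I$ is a curve on which $\lambda$ is \'etale, and the sheaf fails to be lisse exactly at $u_0$. So $u_0$ is an isolated point of the support of the vanishing cycles of $\cP$. Proper base change on a compactification of $\lambda$ shows that $R\lambda_!\cP$ is not lisse on $\A^1$.

By Fourier inversion, the transform of $R\lambda_!\cP$ cannot have finite support. This transform is the restriction of $\widetilde\cP$ to the line spanned by $\lambda$. Such lines cover a dense subset of $\A^n$, so $\widetilde\cP$ has full support.
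\end{proof}

\subsection{Proof of Proposition 2}

The bound $F_p\ll1$ is Lemma~\ref{lem:F}, and is trivial for bounded $p$. Steps 1 to 4 below are unaffected by an affine change of $z$. In those steps we therefore take $B=1$ and $z_0=0$. Since $F^\circ$ is symmetric, we may also suppose $\eta_2\ne0$.

\medskip
\textbf{Step 1: The sheaf attached to $\Psi$.} Let $\cK\ell$ be the weight $0$ sheaf on $\mathbb G_m$ with trace function $\Kl_3$. By \cite[Theorems 4.1.1 and 11.1]{Katz}, it has geometric monodromy group $\mathrm{SL}_3$, its local monodromy at $0$ is unipotent and non-trivial, and it is ramified at $\infty$. Put
\[
\rho(z,g)=\frac{z_1z_2}{g^3(z_1+z_2)},\qquad\rho'(z,g)=\rho(z+g\eta,g),\qquad\cF=\rho'^*\cK\ell\otimes\rho^*\cK\ell^\vee.
\]
The sheaf $\cF$ is lisse outside at most seven planes through the origin. By Lemma~\ref{lem:F}, $\Psi$ is bounded, and it differs from the trace function of $\cF$ by $O(q^{-1/2})$ outside two points of each plane $g=g_0$.

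On a plane $g=g_0\ne0$, the joint monodromy group of the two factors is a subgroup of $\mathrm{SL}_3\times\mathrm{SL}_3$ that surjects onto each factor. Inertia along $z_2=0$ supplies an element $(1,u)$ with $u\ne1$ unipotent. By Goursat's lemma the subgroup is the whole product. So $\cF$ is geometrically irreducible on each of these planes, and hence on $\A^3$.

Choose a point $u_0$ and three planes as follows.
\[
\begin{array}{c|c|c|c|c}
&u_0&\Pi_1&\Pi_2&\Pi_3\\\hline
\eta_1\ne0&(0,-\eta_2,1)&z_1=0&z_2+g\eta_2=0&z_2=0\\
\eta_1=0&(-\eta_2,0,1)&z_2=0&z_1+z_2+g\eta_2=0&z_2+g\eta_2=0
\end{array}
\]
Near $u_0$, the function $\rho$ is a local equation for $\Pi_1$, and $\rho'$ or $1/\rho'$ is a local equation for $\Pi_2$. At a general point of $\Pi_3$, one of $\rho,\rho'$ is a local equation and the other is a unit. The three linear forms are independent, and the first two remain independent when $g$ is fixed.

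It follows that $\cF$ has a corner for the fibration of $\A^3$ by the cosets of any subspace of the $z$-plane. For the whole plane take $u_0$. For a line take a general point of whichever of $\Pi_1,\Pi_2$ is transverse to it. Likewise, the geometrically irreducible sheaf $\cF(u+\zeta)\otimes\cF^\vee(u)$ on $\A^6$ has a corner for the fibres $\zeta=\text{const}$. Take $u=u_0$, with $u+\zeta$ a general point of $\Pi_3$.

Suppose that $\cF(u+\zeta)\otimes\mathcal L_{\psi(\xi\cdot u)}$ is geometrically isomorphic to $\cF$. Translation by $\zeta$ then preserves the ramification locus, and hence each $\Pi_i$. So $\zeta=0$, and taking determinants gives $\xi=0$. Deligne's theorem now shows that $f=|\cA|^2$ satisfies
\begin{equation}\label{nonzero}
f(0)\ll1,\qquad f(t)\ll q^{-1}\quad(t\ne0).
\end{equation}

\textbf{Step 2: Sums over subspaces.} Give the functions on $\F^3$ the inner product defined by averaging. For $t=(\zeta,\xi)$ define the unitary operator $U_t\Psi(u)=\psi(\xi\cdot(u+\zeta/2))\Psi(u+\zeta)$. Then $f(t)=|\langle U_t\Psi,\Psi\rangle|^2$. Moreover $U_tU_{t'}=\psi([t,t']/2)U_{t+t'}$, where $[t,t']=\zeta\cdot\xi'-\zeta'\cdot\xi$. Expanding the projection onto $\Psi$ in the orthogonal basis $(U_t)$ gives the classical self-duality of the squared ambiguity function:
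\begin{equation}\label{selfdual}
f(t)=q^{-3}\sum_{t'\in\F^6}f(t')\psi([t,t']).
\end{equation}
In particular $f$ has non-negative Fourier transform. So every subspace $E$ satisfies
\begin{equation}\label{coset}
\sum_{t\in t_0+E}f(t)\le\sum_{t\in E}f(t).
\end{equation}
If $E$ is isotropic, the $U_t$ with $t\in E$ commute. Let $\Psi_\chi$ be the components of $\Psi$ in their joint eigenspaces. Plancherel's theorem on $E$ gives
\begin{equation}\label{iso}
\sum_{t\in E}f(t)=|E|\sum_\chi\|\Psi_\chi\|^4.
\end{equation}

We claim that
\begin{equation}\label{lag}
\sum_{t\in E}f(t)\ll1\quad\text{for every Lagrangian subspace $E$ containing the $\xi_3$-axis.}
\end{equation}
Such an $E$ lies in $\{\zeta_3=0\}$, so its projection $E_0$ to the $\zeta$-coordinates is a subspace of the $z$-plane. The joint eigenfunctions are supported on cosets of $E_0$. There they have the form $\psi(Q+\text{linear})$, for a fixed quadratic form $Q$. Hence \eqref{iso} equals $q^{-3}\sum_{\F^3}|\widetilde\Psi|^4$, where $\widetilde\Psi$ is the unitary Fourier transform of $\Psi\cdot\psi(-Q)$ along $E_0$.

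We have $\widetilde\Psi\ll q^{1/2}$ everywhere. This is trivial if $\dim E_0\le1$. If $\dim E_0=2$, it follows from Deligne's theorem, as $\cF$ is irreducible of rank $9$ on each plane $g=g_0\ne0$. By Plancherel's theorem and Lemma~\ref{lem:strat}, $\widetilde\Psi\ll1$ on a dense open set. On its complement, Lemma~\ref{lem:flat} gives $\sum|\widetilde\Psi|^2\ll q^2$. Thus $\sum|\widetilde\Psi|^4\ll q^3$, which proves \eqref{lag}.

Next we claim that
\begin{equation}\label{three}
\sum_{t\in E}f(t)\ll q\quad\text{for every subspace $E$ of dimension }3.
\end{equation}
If $E$ is Lagrangian, choose a plane in $E\cap\{\zeta_3=0\}$. This plane lies in a Lagrangian subspace containing the $\xi_3$-axis. As $E$ is a union of $q$ cosets of the plane, \eqref{coset} and \eqref{lag} give the claim.

Otherwise $E=E_1\oplus E_2$, where the line $E_1$ is the radical and $E_2$ is a symplectic plane. Schur orthogonality for the Heisenberg group of $E_2$ gives $\sum_{t\in E_2}|\langle U_t\Phi,\Phi\rangle|^2\le q\|\Phi\|^4$ for every function $\Phi$. These $U_t$ preserve the eigenspaces of $E_1$. Decomposing $\Psi$ under $E_1$ and using \eqref{iso} and \eqref{nonzero}, we get
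\[
\sum_{t\in E}f(t)=q\sum_\chi\sum_{t\in E_2}|\langle U_t\Psi_\chi,\Psi_\chi\rangle|^2\le q^2\sum_\chi\|\Psi_\chi\|^4=q\sum_{t\in E_1}f(t)\ll q.
\]

\textbf{Step 3: A first bound on the strata.} Apply Lemma~\ref{lem:strat} to $q^{3/2}\cA$ over $\F_0=\F_p$. On a stratum $V$ of weight $w$ we have $f\ll q^{w-3}$, and
\begin{equation}\label{lower}
\sum_{t\in V(\F)}f(t)\gg q^{\dim V+w-3}\quad\text{for infinitely many }\F.
\end{equation}
The function $q^{3/2}\cA$ is the unitary Fourier transform in $u$ of $\Psi(u+\zeta)\overline{\Psi(u)}$. So Plancherel's theorem gives $w\le0$ on the open stratum. By Step 1 and Lemma~\ref{lem:flat}, every other stratum has $\codim V\ge w+1$. By \eqref{nonzero} we have $w\le2$, unless $V=\{0\}$, where $w\le3$. Hence
\begin{equation}\label{codim}
\codim V\ge2w,
\end{equation}
except possibly when $w=2$ and $\dim V=3$.

\medskip
\textbf{Step 4: Excluding the exception.} Such a stratum would have $\sum_{V(\F)}f\gg q^2$ infinitely often. We show that each of its geometric components $Y$ satisfies $\sum_{Y(\F)}f\ll q^{3/2}$. Since $V$ is smooth, $Y$ has no $\F$-points unless it is defined over $\F$. If $Y$ lies in an affine subspace of dimension $3$, the bound follows from \eqref{coset} and \eqref{three}.

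Otherwise the affine span of $Y$ has dimension at least $4$. Put $S(t)=\sum_{y\in Y(\F)}\psi([y,t])$. The form $[\,\cdot\,,t]$ is constant on $Y$ for at most $q^2$ values of $t$. For all other $t$, its Artin--Schreier sheaf is geometrically non-trivial on $Y$, because $p>p_0$ exceeds the degree of $Y$. Deligne's theorem then gives $S(t)\ll q^{5/2}$. Also $\sum_t|S(t)|^2\ll q^9$ by Plancherel's theorem.

Let $V_2$ be the union of the strata with $w=2$. It has $O(q^3)$ points, and $f\ll q^{-1}$ there. All other strata satisfy \eqref{codim}, so $\sum_{t\notin V_2}f(t)^2\ll1$. By \eqref{selfdual} and Cauchy--Schwarz,
\[
\sum_{y\in Y(\F)}f(y)=q^{-3}\sum_tf(t)S(t)\ll q^{-3}q^{9/2}+q^{-4}\big(q^3q^{5/2}+q^2q^3\big)\ll q^{3/2}.
\]
So the exception does not occur, and \eqref{codim} holds for every stratum.

\medskip
\textbf{Step 5: Conclusion.} We return to the original coordinates $(t_1,\dots,t_6)$. For the sets $V(\F_p)$, parts (a) and (c) of Lemma~\ref{lem:strat} give properties (i) and (ii) of Definition~\ref{def:ws}, with $w$ replaced by $\max\{w,0\}$. By \eqref{codim} we have $|I|\ge2w$.

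The subspace $E=\{t_1=t_2=t_3=0\}$ is Lagrangian and contains the $\xi_3$-axis. By (c), the set $V(\F)$ meets $O(q^{3-|I\cap\{1,2,3\}|})$ cosets of $E$. By \eqref{coset} and \eqref{lag}, the sum of $f$ over each coset is $O(1)$. Comparing with \eqref{lower}, we find
\[
3-|I|+w\le3-|I\cap\{1,2,3\}|.
\]
This says that $|I\cap\{4,5,6\}|\ge w$. So (iii) holds, and $\Psi$ is well-stratified. \qed

\end{document}
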